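\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{openproblem}[theorem]{Open Problem}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\Ad}{Ad}
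\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}

\title[The Smooth Classification of Noncommutative Tori]
{The Smooth Classification of Noncommutative Tori\\ and of Their Principal Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L87, 58B34 (primary), 46L80, 55R10, 16D90 (secondary)}

\begin{document}

\begin{abstract}
The smooth noncommutative torus $\T^n_\theta$ is the total space of the basic noncommutative principal $\T^n$-bundle over a point. We classify these algebras for all real skew-symmetric matrices $\theta$. Two of them are isomorphic if and only if their matrices are congruent under $\GL_n(\Z)$ modulo integers, and they are Morita equivalent if and only if their matrices lie in the same orbit of $\SO(n,n|\Z)$. Elliott and Li proved the second statement for generic matrices. We need no Diophantine condition: after passing to an algebra of asymptotic sequences along suitably chosen scales, the small divisors disappear. For nondegenerate $\theta$ we also determine the diffeomorphism group of $\T^n_\theta$ modulo approximately inner automorphisms, and we show that the noncommutative principal torus bundles over manifolds with fibre $\T^n_\theta$ are determined by their total spaces.
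\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical principal bundle is a manifold with a free and proper action of a Lie group. The manifold alone says rather little about the action. For example, $S^2\times S^3$ is the total space of infinitely many inequivalent principal circle bundles over $S^2\times S^2$ (cf.\ \cite{WZ90}). In Noncommutative Geometry the total space is an algebra, and asking what it knows about the bundle amounts to an isomorphism problem for algebras. We study this problem for the noncommutative principal torus bundles introduced by Wagner \cite{Wag13}:

\begin{definition}
(Noncommutative principal torus bundles). A smooth action of $\T^n$ on a unital locally convex algebra is a \emph{trivial noncommutative principal $\T^n$-bundle} if there is an invertible element of every weight $k\in\Z^n$. It is a \emph{noncommutative principal $\T^n$-bundle} if it has this property locally, that is, after smooth localization at sufficiently many invariant central elements.
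\end{definition}

The basic examples have a point as their base:

\begin{example}
(Smooth noncommutative tori). For a real skew-symmetric $n\times n$ matrix $\theta$, let $A_\theta$ be the universal C*-algebra generated by unitaries $U_1,\ldots,U_n$ subject to $U_jU_l=\exp(2\pi\ii\theta_{jl})U_lU_j$. The \emph{smooth noncommutative torus} $\T^n_\theta\subseteq A_\theta$ consists of the series $\sum_{k\in\Z^n}a_kU^k$ with rapidly decreasing coefficients, where $U^k:=U_1^{k_1}\cdots U_n^{k_n}$. Giving $U^k$ the weight $k$ turns $\T^n_\theta$ into a trivial noncommutative principal $\T^n$-bundle.
\end{example}

A classification theory for noncommutative principal torus bundles is asked for in \cite[Section 9]{Wag13}. If isomorphisms are required to respect the action, much is known; see \cite{SW17} for the C*-algebraic setting. If the action is forgotten, the problem is difficult even over a point. There it is the problem of classifying the smooth noncommutative tori, which goes back to the 1980s.

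To state its solution, let $\SO(n,n|\Z)$ be the group of integer $2n\times 2n$ matrices of determinant one which preserve the quadratic form $(v,u)\mapsto v\cdot u$ on $\Z^n\oplus\Z^n$. Following Rieffel and Schwarz \cite{RS99}, we put
\[
g\theta:=(a\theta+b)(c\theta+d)^{-1}\quad\text{for}\quad g=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\SO(n,n|\Z),
\]
provided that $c\theta+d$ is invertible. We write $\theta\equiv\theta'$ if $\theta-\theta'$ has integer entries.

\begin{theoA}
Let $\theta$ and $\theta'$ be arbitrary real skew-symmetric matrices of sizes $n$ and $n'$.
\begin{itemize}
\item[(a)] The algebras $\T^n_\theta$ and $\T^{n'}_{\theta'}$ are isomorphic if and only if $n=n'$ and $\theta'\equiv W^\top\theta W$ for some $W\in\GL_n(\Z)$.
\item[(b)] They are Morita equivalent if and only if $n=n'$ and $\theta=g\theta'$ for some $g\in\SO(n,n|\Z)$.
\end{itemize}
\end{theoA}

Part (a) says that the algebra $\T^n_\theta$ determines its principal bundle structure, up to isomorphism and an automorphism of $\T^n$. For the irrational rotation algebras this holds already on the level of C*-algebras \cite{Rie81}. In higher dimensions the C*-algebra retains less information, and the C*-analogue of Theorem A is false (cf.\ \cite{RS99,EL08}). The isomorphism problem was taken up in the series \cite{DEKR85,CEGJ85,BCEN87}, where it is treated under restrictions on the dimension or on the arithmetic of $\theta$. The ``if'' part of (b) was proved on a dense set of matrices by Rieffel and Schwarz \cite{RS99} and in general by Li \cite{Li04}. Schwarz \cite{Sch98} proved the converse for equivalences which are compatible with the canonical derivations. The closest earlier result is that of Elliott and Li \cite{EL07}, who proved the converse for all Morita equivalences, but only for generic $\theta$. To the best of our knowledge, neither (a) nor (b) was known for all matrices.

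The obstacle is a small divisor problem. One would like to carry the canonical derivations of one torus over to the other and to recognize them there, up to inner derivations. This requires dividing Fourier coefficients by the distance from $\theta k$ to $\Z^n$. If $\theta$ is too well approximated by resonant matrices, the resulting series diverge, and $\T^n_\theta$ really has additional outer derivations \cite{BEJ84}.

In Sections \ref{sec:scales} and \ref{sec:der} we get around this obstacle. We show that every matrix has a sequence of scales at which each divisor is either polynomially large or negligibly small. We then embed $\T^n_\theta$ into the algebra of sequences of polynomial growth in these scales, taken modulo negligible sequences. In the larger algebra the very small divisors are zero, the corresponding Fourier modes are central, and all other divisors can be inverted. As a result, every continuous derivation of $\T^n_\theta$ becomes the sum of an inner derivation and a combination of the canonical ones with central coefficients.

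Section \ref{sec:forms} collects the facts on differential forms that we need. In Section \ref{sec:chern} we compute, inside the larger algebra, how the Chern character transforms under a Morita equivalence. The resulting formula involves only ordinary complex numbers, and Theorem A is deduced from it in Section \ref{sec:class}.

Section \ref{sec:diff} describes the isomorphisms themselves. We call $\theta$ \emph{nondegenerate} if $\theta k\notin\Z^n$ for all $k\in\Z^n\setminus\{0\}$. Let $\Diff(\T^n_\theta)$ be the group of $*$-automorphisms of $\T^n_\theta$. Let $\overline{\Inn}(\T^n_\theta)$ consist of those $*$-automorphisms which are pointwise limits, in the Fr\'echet topology, of a sequence of conjugations by unitaries of $\T^n_\theta$.

\begin{theoB}
For every nondegenerate $\theta$ there is a short exact sequence of groups
\[
1\longrightarrow\overline{\Inn}(\T^n_\theta)\longrightarrow\Diff(\T^n_\theta)\longrightarrow\{W\in\GL_n(\Z):\,W^\top\theta W\equiv\theta\}\longrightarrow 1.
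\]
\end{theoB}

For $n=2$ and Diophantine $\theta$, Elliott \cite{Ell86} showed that every diffeomorphism is a product of an inner automorphism, a translation and a linear automorphism. Kodaka \cite{Kod90} showed that this can fail for other irrational $\theta$. Theorem B says that it remains true in the limit, in all dimensions.

In Section \ref{sec:bundles} we pass from a point to a manifold. A principal $\T^n$-bundle $P\to M$ gives rise to the algebra bundle $\A(P,\theta):=P\times_{\T^n}\T^n_\theta$, whose smooth sections form a noncommutative principal $\T^n$-bundle \cite[Section 8, Example 2]{Wag13}. We write $L_k(P):=P\times_{\T^n}\C U^k$ for its line subbundle of weight $k$. In contrast to the classical situation, the total space determines everything:

\begin{theoC}
Let $P\to M$ and $P'\to M'$ be principal bundles over connected manifolds with structure groups $\T^n$ and $\T^{n'}$, and let $\theta$ and $\theta'$ be nondegenerate. The following statements are equivalent:
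\begin{itemize}
\item[(a)] The algebras $\Gamma\A(P,\theta)$ and $\Gamma\A(P',\theta')$ are isomorphic.
\item[(b)] We have $n=n'$, and there are a diffeomorphism $f:M\to M'$ and $W\in\GL_n(\Z)$ with $\theta'\equiv W^\top\theta W$ and $f^*L_k(P')\cong L_{Wk}(P)$ for all $k\in\Z^n$.
\item[(c)] We have $n=n'$, and there is an isomorphism of Fr\'echet $*$-algebras from $\Gamma\A(P',\theta')$ onto $\Gamma\A(P,\theta)$ which intertwines the torus actions up to an automorphism of $\T^n$.
\end{itemize}
\end{theoC}

The final section lists questions which remain open, and Appendix \ref{app:cont} shows that the isomorphisms we consider are automatically continuous.

Several ingredients are borrowed. The strategy of transporting derivations is that of \cite{CEGJ85,Ell86,EL07}, and the spinor argument of Section \ref{sec:class} is due to Schwarz \cite{Sch98}. The gauge theory of Section \ref{sec:diff} is modelled on \cite{CR87,Ell86}. Algebras of moderate sequences modulo negligible ones were introduced by Colombeau \cite{Col84}, and the separation of resonant from non-resonant modes is familiar from KAM theory.

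\section*{Preliminaries and Notations}

Algebras are complex and unital. Isomorphisms are only assumed to be linear and multiplicative. Manifolds are finite-dimensional, second countable and without boundary. We put $\T^n=\R^n/\Z^n$ and $\ee(t):=\exp(2\pi\ii t)$, and we write $\be_1,\ldots,\be_n$ for the standard basis of $\Z^n$. For $x\in\R^n$ let $|x|:=\sum_j|x_j|$ and $\langle x\rangle:=\max_j\dist(x_j,\Z)$.

The following symbols are used for all noncommutative tori alike. The topology of $\T^n_\theta$ is given by the submultiplicative norms
\[
\|a\|_s:=\sum_k(1+|k|)^s|a_k|,\qquad s\in\mathbb N_0.
\]
The torus acts by $\alpha_t(U^k):=\ee(k\cdot t)U^k$, with generators $\delta_j(U^k):=2\pi\ii k_jU^k$. The C*-norms of all iterated derivatives define the same topology. The conjugations $\sigma_m:=\Ad(U^m)$ satisfy
\[
\sigma_m(U^k)=\ee(m^\top\theta k)U^k,
\]
so they form an action of $\Z^n$ which is isometric for each $\|\cdot\|_s$. The formula $\tau(a):=a_0$ defines a faithful trace on $A_\theta$, which we extend to matrices by summing over the diagonal. The algebra $\M_N(\T^n_\theta)$ is closed under the holomorphic functional calculus of $\M_N(A_\theta)$. Hence its idempotents are similar to projections, and $K_0(\T^n_\theta)=K_0(A_\theta)$. We identify $\T^{n+1}_{\theta\oplus0}$ with $C^\infty(\T,\T^n_\theta)$.

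An idempotent $p\in\M_N(A)$ is \emph{full} if it generates $\M_N(A)$ as a two-sided ideal. An algebra is Morita equivalent to $A$ if and only if it is isomorphic to $p\M_N(A)p$ for some full idempotent $p$. In this case $z\mapsto zp$ maps the centre of $A$ bijectively onto the centre of $p\M_N(A)p$, and the inclusion into $\M_N(A)$ induces an isomorphism of $K_0$-groups.

\section{Scales and Generalized Elements}\label{sec:scales}

In this section we construct the algebra in which our computations take place. By a \emph{scale} we mean a sequence of integers $2\le Q_1<Q_2<\cdots$. The next lemma is the only arithmetic input of the paper.

\begin{lemma}\label{gap}
\emph{(}Gap lemma\emph{)}. For every real $n\times n$ matrix $\theta$ there are a scale $(Q_\nu)$ and a number $L$ such that, for all $\nu$ and all $k\in\Z^n$ with $|k|\le Q_\nu$,
\[
\langle\theta k\rangle\ge Q_\nu^{-L}\qquad\text{or}\qquad\langle\theta k\rangle\le Q_\nu^{-\nu}.
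\]
We call such a scale \emph{adapted to $\theta$}.
\end{lemma}

\begin{proof}
(i) For positive integers $K$ and $Q$, let $V_K(Q)\subseteq\R^n$ be the linear span of
\[
\{k\in\Z^n:\,|k|\le Q,\ \langle\theta k\rangle\le Q^{-K}\}.
\]
The integers $d_K:=\limsup_{Q\to\infty}\dim V_K(Q)$ do not increase with $K$. So there are $L\ge n+1$ and $d$ with $d_K=d$ for all $K\ge L$. Given $\nu$, put $K:=\max\{L,\nu+n+1\}$. We choose $Q=Q_\nu$, larger than $n$ and than the preceding terms of the scale, such that $\dim V_K(Q)=d$ and $\dim V_L(Q)\le d$. Since $V_K(Q)\subseteq V_L(Q)$, these two spaces coincide.

(ii) Let $|k|\le Q$ and $\langle\theta k\rangle<Q^{-L}$. Then $k\in V_K(Q)$. Choose a basis $k^{(1)},\ldots,k^{(d)}$ of $V_K(Q)$ from its defining set. Cramer's rule and Hadamard's inequality give a relation $qk=\sum_jq_jk^{(j)}$ with integers $1\le q\le Q^n$ and $|q_j|\le Q^n$. Hence
\[
\langle q\theta k\rangle\le nQ^{n-K}\le Q^{-\nu}.
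\]
On the other hand, $q\langle\theta k\rangle<Q^{n-L}\le\frac12$, so that $\langle q\theta k\rangle=q\langle\theta k\rangle$. Thus $\langle\theta k\rangle\le Q^{-\nu}$.
\end{proof}

\begin{definition}
(Generalized elements). Fix a scale $(Q_\nu)$. A sequence $(x_\nu)$ in a Fr\'echet space $X$ is \emph{moderate} if for each continuous seminorm there is a $K$ with $\|x_\nu\|=O(Q_\nu^K)$. It is \emph{negligible} if $\|x_\nu\|=O(Q_\nu^{-K})$ for each continuous seminorm and every $K$. We write $X^\sharp$ for the space of moderate sequences modulo the negligible ones.
\end{definition}

The constant sequences embed $X$ into $X^\sharp$. Continuous linear and bilinear maps extend termwise, and we keep their names. In particular, if $A=\T^n_\theta$, then $A^\sharp$ is a $*$-algebra over $\C^\sharp$ with derivations $\delta_j$, automorphisms $\sigma_m$ and a trace $\tau:A^\sharp\to\C^\sharp$. By a \emph{multiplier} we mean an operator $\sum a_kU^k\mapsto\sum\rho(k)a_kU^k$ with $\rho$ bounded. Multipliers are continuous and commute with all $\sigma_m$.

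\begin{lemma}\label{centre}
For $A=\T^n_\theta$, any scale and $b\in A^\sharp$, the following assertions hold:
\begin{itemize}
\item[(a)] The element $b$ is central if and only if $\sigma_{\be_l}b=b$ for all $l$. In particular, the centre of $A^\sharp$ is invariant under all multipliers and all $\delta_j$.
\item[(b)] If $b-\sigma_{\be_l}b$ is central for some $l$, then $b-\sigma_{\be_l}b=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose that $\varepsilon_\nu:=\max_l\|\sigma_{\be_l}b_\nu-b_\nu\|_s$ is negligible for each $s$. Since the $\sigma_m$ are isometric, we have $\|\sigma_kb_\nu-b_\nu\|_s\le|k|\varepsilon_\nu$. Now $[U^k,b_\nu]=(\sigma_kb_\nu-b_\nu)U^k$ gives $\|[a,b_\nu]\|_s\le\varepsilon_\nu\|a\|_{s+1}$ for all $a\in A$. Hence $b$ is central. The converse is clear.

(b) Put $\sigma:=\sigma_{\be_l}$ and $z_\nu:=b_\nu-\sigma b_\nu$. By assumption $\varepsilon_\nu:=\|\sigma z_\nu-z_\nu\|_s$ is negligible. From $\sum_{j=0}^{r-1}\sigma^jz_\nu=b_\nu-\sigma^rb_\nu$ we obtain
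\[
r\|z_\nu\|_s\le2\|b_\nu\|_s+r^2\varepsilon_\nu
\]
for every positive integer $r$. Taking $r=Q_\nu^K$ with $K$ arbitrary shows that $(z_\nu)$ is negligible.
\end{proof}

\section{Derivations without Small Divisors}\label{sec:der}

We now show that the gap lemma can replace a Diophantine condition.

\begin{theorem}\label{derivations}
\emph{(}Decomposition of derivations\emph{)}. Let $D$ be a continuous derivation of $A=\T^n_\theta$, and fix a scale adapted to $\theta$. Then there are central elements $f_1,\ldots,f_n\in A^\sharp$ and an element $h\in A^\sharp$ such that
\[
Da=\sum_{l=1}^nf_l\,\delta_la+[h,a]\qquad\text{for all }a\in A^\sharp.
\]
They can be chosen such that the following assertions hold:
\begin{itemize}
\item[(a)] If $D$ commutes with the involution, then $f_l^*=f_l$ and $h^*=-h$.
\item[(b)] If $\theta$ is nondegenerate, then each $f_l$ is represented by a sequence which converges in $A$ to a scalar.
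\end{itemize}
\end{theorem}

\begin{proof}
The proof is divided into four steps:

(i) Put $c(k):=(2\pi\ii)^{-1}D(U^k)(U^k)^{-1}\in A$. The Leibniz rule gives $c(k+k')=c(k)+\sigma_kc(k')$. Writing $\chi_m(k):=\ee(k^\top\theta m)$, the $m$-th Fourier coefficients therefore satisfy
\begin{equation}\label{cocycle}
c(k+k')_m=c(k)_m+\chi_m(k)\,c(k')_m.
\end{equation}
The numbers $\rho_m:=\max_l|c(\be_l)_m|$ decrease rapidly in $m$. Write $k$ as a sum of $|k|$ vectors $\pm\be_l$ and apply (\ref{cocycle}) repeatedly. This expresses $c(k)_m$ as a sum of $|k|$ terms $\pm\chi_m(k')c(\be_l)_m$ with $|k'|\le|k|$. Since $|\chi_m(k')-1|\le2\pi|k'|\langle\theta m\rangle$, we get
\begin{equation}\label{estimates}
|c(k)_m|\le|k|\rho_m,\qquad\Big|c(k)_m-\sum_lk_lc(\be_l)_m\Big|\le2\pi|k|^2\langle\theta m\rangle\rho_m.
\end{equation}

(ii) Split the set of all $m$ with $|m|\le Q_\nu$ into the set $R_\nu$ on which $\langle\theta m\rangle\le Q_\nu^{-\nu}$ and its complement $N_\nu$. For $m\in N_\nu$, Lemma \ref{gap} provides an index $j$ with $|1-\chi_m(\be_j)|\ge4Q_\nu^{-L}$. We put $h_m:=2\pi\ii\,c(\be_j)_m/(1-\chi_m(\be_j))$. The left-hand side of (\ref{cocycle}) is symmetric in $k$ and $k'$, and taking $k'=\be_j$ yields
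\begin{equation}\label{coboundary}
2\pi\ii\,c(k)_m=(1-\chi_m(k))h_m\qquad\text{for all }k\in\Z^n,\ m\in N_\nu.
\end{equation}
We define
\[
f_{l,\nu}:=\sum_{m\in R_\nu}c(\be_l)_mU^m,\qquad h_\nu:=\sum_{m\in N_\nu}h_mU^m.
\]
The sequence $(f_{l,\nu})$ is bounded in $A$, and $\|h_\nu\|_s=O(Q_\nu^L)$ for each $s$. So these sequences define elements $f_l$ and $h$ of $A^\sharp$. Moreover,
\[
\|\sigma_{\be_j}f_{l,\nu}-f_{l,\nu}\|_s\le2\pi Q_\nu^{-\nu}\|c(\be_l)\|_s,
\]
so $f_l$ is central by Lemma \ref{centre} (a).

(iii) Let $D_\nu a:=Da-\sum_lf_{l,\nu}\delta_la-[h_\nu,a]$. Then
\[
D_\nu(U^k)(U^k)^{-1}=2\pi\ii\Big(c(k)-\sum_lk_lf_{l,\nu}\Big)-(h_\nu-\sigma_kh_\nu).
\]
By (\ref{coboundary}), the Fourier coefficients of this element vanish on $N_\nu$. The remaining ones are controlled by (\ref{estimates}). Summing over $k$, which is allowed because $D$ is continuous, we obtain $\|D_\nu a\|_s\le\varepsilon_{\nu,s}\|a\|_{s+2}$ for all $a\in A$, where
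\[
\varepsilon_{\nu,s}:=4\pi^2Q_\nu^{-\nu}\sum_m(1+|m|)^s\rho_m+2\pi\sum_{|m|>Q_\nu}(1+|m|)^s\rho_m.
\]
This sequence is negligible. Hence $(D_\nu)$ maps moderate sequences to negligible ones, which is the asserted decomposition.

(iv) If $Da=(D(a^*))^*$, then the decomposition also holds with $f_l^*$ and $-h^*$ in place of $f_l$ and $h$. Averaging the two decompositions gives (a). If $\theta$ is nondegenerate, then each $m\ne0$ lies in only finitely many $R_\nu$, whereas $0$ lies in all of them. Hence $f_{l,\nu}\to c(\be_l)_0$ in $A$ by dominated convergence. Convergence to a scalar is not affected by the averaging, so (b) holds.
\end{proof}

\section{Differential Forms and the Chern Character}\label{sec:forms}

Let $A=\T^n_\theta$, and let $R$ stand for $A$ or $A^\sharp$. We write $\Lambda\C^n$ for the exterior algebra on generators $dx_1,\ldots,dx_n$, and $\Lambda\Z^n$ for the subring which they generate. A vector $u\in\C^n$ is identified with $\sum_ju_jdx_j$, and $\iota_v$ denotes contraction with $v\in\C^n$. The graded algebra $\Omega(R):=R\otimes\Lambda\C^n$ carries the differential
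\[
d(a\otimes\xi):=\sum_j\delta_ja\otimes dx_j\wedge\xi,
\]
and the same goes for matrices over $R$. The trace and the involution are applied to the coefficients. Then $\tau$ vanishes on exact forms and on graded commutators. A form is called \emph{central} if its coefficients are central in $R$. Finally, $[A,A]$ denotes the linear span, not its closure, of the commutators in $A$.

\begin{lemma}\label{poincare}
\emph{(}Poincar\'e lemma\emph{)}. Define a continuous operator $G$ on $\Omega(A)$ by $G(1\otimes\xi):=0$ and $G(U^k\otimes\xi):=(2\pi\ii\,k\cdot k)^{-1}U^k\otimes\iota_k\xi$ for $k\neq0$. Then the following assertions hold:
\begin{itemize}
\item[(a)] On $\Omega(R)$ we have $dG+Gd=\id-\tau$. The operator $G$ commutes with the involution and preserves central forms.
\item[(b)] If $\gamma\in\Omega(A)$ and $d\gamma\in[A,A]\otimes\Lambda\C^n$, then $\gamma-\tau(\gamma)-dG\gamma\in[A,A]\otimes\Lambda\C^n$.
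\end{itemize}
\end{lemma}

\begin{proof}
(a) On the $k$-th Fourier mode, $d$ is exterior multiplication by $2\pi\ii k$. This gives the identity. On coefficients $G$ acts by the multipliers $\rho_j(k)=k_j/(2\pi\ii\,k\cdot k)$, which satisfy $\overline{\rho_j(k)}=\rho_j(-k)$. The remaining claims follow from this and Lemma \ref{centre} (a).

(b) By (a) it suffices to show that $[A,A]$ is invariant under multipliers. This follows from the equality
\[
[A,A]=\sum_l(\sigma_{\be_l}-\id)A.
\]
Here ``$\supseteq$'' is clear. For the other inclusion we write $\sigma_k-\id=\sum_l(\sigma_{\be_l}-\id)P_{l,k}$, where $P_{l,k}$ is a signed sum of $|k_l|$ of the isometries $\sigma_m$. Then
\[
[a,b]=\sum_ka_k(\sigma_k-\id)(bU^k)=\sum_l(\sigma_{\be_l}-\id)\sum_ka_kP_{l,k}(bU^k),
\]
and the inner series converge in $A$.
\end{proof}

Connes' Chern character \cite{Con80} of an idempotent $p\in\M_N(A)$ is the form
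\[
\ch(p):=\tau\Big(p\exp\Big(\frac{p\,dp\,dp}{2\pi\ii}\Big)\Big)\in\Lambda^{\mathrm{ev}}\C^n.
\]
It induces an additive map on $K_0(A)$. We recall the Chern--Weil calculus behind it. This calculus is purely algebraic and is therefore available over $A^\sharp$.

\begin{remark}\label{chernweil}
(Connections). Let $p\in\M_N(A)$ be an idempotent and $\eta=p\eta p\in\Omega^1(\M_N(R))$. The operator $\mathcal D\xi:=p\,d\xi+\eta\xi$ on $p\,\Omega(R)^N$ is called a connection. Its square is left multiplication by the curvature $F:=p\,dp\,dp+p(d\eta)p+\eta^2$. For a form $x=pxp$, the graded commutator $[\mathcal D,x]$ is left multiplication by
\[
\nabla x:=p(dx)p+[\eta,x].
\]
Thus $\nabla$ is a graded derivation with $\nabla p=0$, $\nabla^2x=[F,x]$ and $\nabla F=0$. Since $p(dp)p=0$, we also have $\tau\circ\nabla=0$. We use three consequences:
\begin{itemize}
\item[(a)] $\ch(p)=\tau(p\exp(F/2\pi\ii))$. Indeed, if $F_t$ and $\nabla_t$ belong to $t\eta$, then $\tau(F_t^m)$ is a polynomial in $t$ with derivative $m\tau(\nabla_t(\eta F_t^{m-1}))=0$.
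\item[(b)] If $q=pqp$ is an idempotent, then the connection $q\mathcal D$ on $q\,\Omega(R)^N$ has curvature $qFq+q(\nabla q)^2$. This follows from $\mathcal Dq=q\mathcal D+\nabla q$ and $q(\nabla q)q=0$.
\item[(c)] If $\zeta\in\Omega(R)$ is closed and central and $\nabla x=0$, then $\tau(\zeta x)=\tau(\zeta)\wedge\tau(x)$. Indeed, Lemma \ref{poincare} (a) gives $\zeta x-\tau(\zeta)x=(dG\zeta)x=\nabla((G\zeta)x)$.
\end{itemize}
\end{remark}

The range of the Chern character was computed by Elliott. Put $I_\theta:=\frac12\sum_{j,l}\theta_{jl}\,\iota_{\be_j}\iota_{\be_l}$.

\begin{theorem}\label{elliott}
\emph{(}Elliott \cite{Ell84}, see also \cite{Rie88}\emph{)}. There is a sign $\varepsilon\in\{\pm1\}$ such that, for all $n$ and $\theta$,
\[
\ch(K_0(\T^n_\theta))=\exp(\varepsilon I_\theta)\,\Lambda^{\mathrm{ev}}\Z^n.
\]
\end{theorem}

The sign depends only on conventions, and its value will play no role.

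\section{The Chern Character under a Morita Equivalence}\label{sec:chern}

Throughout this section let $A=\T^n_\theta$ and $B=\T^{n'}_{\theta'}$, let $p\in\M_N(A)$ be a full projection, and let
\[
\varphi:B\longrightarrow C:=p\M_N(A)p
\]
be an isomorphism of algebras. By Proposition \ref{continuity}, $\varphi$ is a homeomorphism. We put $V_l:=\varphi(U_l)$, and inverses of these elements are taken in $C$.

\begin{definition}
(The winding matrix). The \emph{winding matrix} of $\varphi$ is the complex $n\times n'$ matrix $W=W(\varphi)$ with entries
\[
W_{jl}:=\frac{\tau(V_l^{-1}\delta_jV_l)}{2\pi\ii\,\tau(p)}.
\]
We write $\Lambda W:\Lambda\C^{n'}\to\Lambda\C^n$ for the algebra homomorphism with $dx_l\mapsto W\be_l$.
\end{definition}

\begin{construction}\label{constr}
(Comparing the two differential calculi). Fix a scale adapted to $\theta'$, and use it for both $A$ and $B$. Then $\varphi$ extends to an isomorphism from $B^\sharp$ onto $C^\sharp=p\M_N(A^\sharp)p$, and $p$ is full in $\M_N(A^\sharp)$. For $1\le j\le n$ the map $b\mapsto\varphi^{-1}(p\,\delta_j(\varphi(b))\,p)$ is a continuous derivation of $B$. By Theorem \ref{derivations} it has the form
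\[
b\mapsto\sum_lf_{jl}\delta_lb+[h_j,b]
\]
on $B^\sharp$, with central $f_{jl}$. We write $\varphi(f_{jl})=z_{jl}p$ with $z_{jl}$ central in $A^\sharp$, and we put
\[
\omega_l:=\sum_jz_{jl}\,dx_j,\qquad\eta:=-\sum_j\varphi(h_j)\,dx_j.
\]
Let $\nabla$ and $F$ be associated with $p$ and $\eta$ as in Remark \ref{chernweil}. Then
\begin{equation}\label{intertwine}
\nabla\varphi(b)=\sum_l\varphi(\delta_lb)\,\omega_l\qquad\text{for all }b\in B^\sharp.
\end{equation}
\end{construction}

\begin{lemma}\label{closed}
In the situation of Construction \ref{constr}, the following assertions hold:
\begin{itemize}
\item[(a)] The central forms $\omega_l$ are closed, and $\tau(\omega_l)=W\be_l$.
\item[(b)] We have $F=2\pi\ii\,\zeta p$ for a closed central form $\zeta\in\Omega^2(A^\sharp)$.
\item[(c)] The form $\beta:=\tau(\zeta)$ lies in $\Lambda^2\C^n$, and $\ch(p)=\tau(p)\exp(\beta)$.
\end{itemize}
\end{lemma}

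\begin{proof}
(i) Equation (\ref{intertwine}) gives $\nabla V_l=2\pi\ii\,\omega_lV_l$. We apply $\nabla$ once more and use $\omega_l^2=0$. This yields $[F,V_l]=2\pi\ii\,(d\omega_l)V_l$, that is,
\[
F-V_lFV_l^{-1}=2\pi\ii\,(d\omega_l)p.
\]
The coefficients on the right are central in $C^\sharp$. Applying $\varphi^{-1}$ and Lemma \ref{centre} (b), we see that both sides vanish. Hence $d\omega_l=0$, and $F$ commutes with all $V_l$. By Lemma \ref{centre} (a), the coefficients of $F$ are central in $C^\sharp$. So $F=2\pi\ii\,\zeta p$ with $\zeta$ central, and $\nabla F=0$ gives $d\zeta=0$.

(ii) The commutator term in $\nabla V_l$ does not contribute to $\tau(V_l^{-1}\nabla V_l)$. Therefore Remark \ref{chernweil} (c) shows that
\[
2\pi\ii\,\tau(p)W\be_l=\tau(V_l^{-1}\nabla V_l)=2\pi\ii\,\tau(\omega_lp)=2\pi\ii\,\tau(p)\tau(\omega_l).
\]

(iii) By Remark \ref{chernweil} (a) and (c), $\ch(p)=\tau(\exp(\zeta)p)=\tau(p)\exp(\beta)$. In particular, $\tau(p)\beta$ is the degree two part of $\ch(p)$. So the coefficients of $\beta$, which a priori lie in $\C^\sharp$, belong to $\C$.
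\end{proof}

In the following theorem all traces of the scale have disappeared.

\begin{theorem}\label{transport}
\emph{(}Transformation of the Chern character\emph{)}. There is a form $\beta\in\Lambda^2\C^n$ with $\ch(p)=\tau(p)\exp(\beta)$, and every idempotent $q\in\M_r(B)$ satisfies
\[
\ch(\varphi(q))=\ch(p)\wedge(\Lambda W)(\ch(q)).
\]
\end{theorem}

\begin{proof}
The first assertion is Lemma \ref{closed} (c). The second one is proved in three steps:

(i) Since the $\omega_l$ are central $1$-forms, the formula
\[
\widehat\varphi(b\,dx_{l_1}\cdots dx_{l_m}):=\varphi(b)\,\omega_{l_1}\cdots\omega_{l_m}
\]
defines a homomorphism of graded algebras on $\Omega(B)$. It satisfies $\widehat\varphi\circ d=\nabla\circ\widehat\varphi$, by (\ref{intertwine}) and because the $\omega_l$ are closed. Consider the linear map
\[
J:\Omega(B)\to\C^\sharp\otimes\Lambda\C^n,\qquad J(x):=\tau\big(\exp(\zeta)\,\widehat\varphi(x)\big).
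\]
It vanishes on $[B,B]\otimes\Lambda\C^{n'}$, because $\zeta$ and the $\omega_l$ are central. It vanishes on exact forms, because $J(dx)=\tau(\nabla(\exp(\zeta)\widehat\varphi(x)))=0$. On a constant form $\xi\in\Lambda\C^{n'}$, Remark \ref{chernweil} (c) and Lemma \ref{closed} give
\[
J(\xi)=\tau(p)\exp(\beta)\wedge(\Lambda W)(\xi)=\ch(p)\wedge(\Lambda W)(\xi).
\]

(ii) We apply Remark \ref{chernweil} (b) to the direct sum of $r$ copies of our connection and to the idempotent $\varphi(q)$. The resulting connection has curvature
\[
2\pi\ii\,\zeta\varphi(q)+\widehat\varphi(q\,dq\,dq).
\]
Hence Remark \ref{chernweil} (a) shows that $\ch(\varphi(q))=J(\gamma)$, where
\[
\gamma:=\tr\Big(q\exp\Big(\frac{q\,dq\,dq}{2\pi\ii}\Big)\Big)\in\Omega(B)
\]
and $\tr:\M_r(B)\to B$ is the sum of the diagonal entries.

(iii) We have $(q\,dq\,dq)^m=q(dq)^{2m}$, and the differential of this form is $(dq)^{2m+1}$. The involutive element $u:=2q-1$ anticommutes with $dq$, so that $2(dq)^{2m+1}=[u,u(dq)^{2m+1}]$. It follows that $d\gamma\in[B,B]\otimes\Lambda\C^{n'}$. By Lemma \ref{poincare} (b) and part (i), we get $J(\gamma)=J(\tau(\gamma))$. Since $\tau(\gamma)=\ch(q)$, the claim follows.
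\end{proof}

\section{The Classification of Smooth Noncommutative Tori}\label{sec:class}

We now combine Theorem \ref{transport} with the integrality contained in Elliott's theorem.

\begin{theorem}\label{main}
Let $\varphi:\T^{n'}_{\theta'}\to p\M_N(\T^n_\theta)p$ be an isomorphism, where $p$ is a full projection, and let $W$ be its winding matrix. Then $n=n'$, and the following assertions hold:
\begin{itemize}
\item[(a)] We have $\theta=g\theta'$ for some $g\in\SO(n,n|\Z)$.
\item[(b)] If $N=1$ and $p=1$, then $W\in\GL_n(\Z)$ and $\theta'\equiv W^\top\theta W$.
\end{itemize}
\end{theorem}

\begin{proof}
The proof is divided into four steps:

(i) To bring the odd forms into play, we add a circle. Applying $\varphi$ pointwise gives an isomorphism
\[
\varphi_+:\T^{n'+1}_{\theta'\oplus0}\to p\M_N(\T^{n+1}_{\theta\oplus0})p.
\]
Its winding matrix is $W\oplus1$, and it induces an isomorphism $K_0(\T^{n'+1}_{\theta'\oplus0})\to K_0(\T^{n+1}_{\theta\oplus0})$. We identify $\Lambda^{\mathrm{ev}}\C^{n+1}$ with $\Lambda\C^n$ by $\xi+\xi'\wedge dx_{n+1}\mapsto\xi+\xi'$, and likewise for $n'$. By Theorems \ref{transport} and \ref{elliott}, the linear map
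\[
S:\Lambda\C^{n'}\to\Lambda\C^n,\qquad S\xi:=\tau(p)\exp(\beta)\wedge(\Lambda W)(\xi),
\]
maps $\exp(\varepsilon I_{\theta'})\Lambda\Z^{n'}$ onto $\exp(\varepsilon I_\theta)\Lambda\Z^n$. In particular $S$ is surjective, so $n'\ge n$. Since Morita equivalence is symmetric, $n=n'$. Consequently $S$ and $W$ are invertible, and
\[
\Psi:=\exp(-\varepsilon I_\theta)\,S\exp(\varepsilon I_{\theta'})
\]
maps the lattice $\Lambda\Z^n$ bijectively onto itself.

(ii) For $v,u\in\C^n$ consider the operator $\kappa(v,u):=\iota_v+u\wedge$ on $\Lambda\C^n$. Let $\widehat\beta$ be the skew-symmetric matrix defined by $\widehat\beta v:=-\iota_v\beta$. The canonical anticommutation relations give
\begin{align*}
\exp(I_\theta)\,\kappa(v,u)\exp(-I_\theta)&=\kappa(v+\theta u,u),\\
\exp(\beta)\,\kappa(v,u)\exp(-\beta)&=\kappa(v,u+\widehat\beta v),\\
(\Lambda W)\,\kappa(v,u)\,(\Lambda W)^{-1}&=\kappa((W^\top)^{-1}v,Wu).
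\end{align*}
Hence $\Psi\kappa(y)\Psi^{-1}=\kappa(g_0y)$ for all $y\in\C^{2n}$, where
\begin{equation}\label{gzero}
g_0:=\begin{pmatrix}1&-\varepsilon\theta\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\ \widehat\beta&1\end{pmatrix}
\begin{pmatrix}(W^\top)^{-1}&0\\0&W\end{pmatrix}
\begin{pmatrix}1&\varepsilon\theta'\\0&1\end{pmatrix}.
\end{equation}
Each factor has determinant one and preserves the form $v\cdot u$. Evaluating $\kappa(y)$ on $1$ and on the $dx_j$ shows that it maps $\Lambda\Z^n$ into itself if and only if $y\in\Z^{2n}$. Part (i) therefore implies that $g_0\in\SO(n,n|\Z)$.

(iii) By (\ref{gzero}), $g_0$ maps $(-\varepsilon\theta'u,u)$ to $(-\varepsilon\theta Wu,Wu)$. Let $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SO(n,n|\Z)$ be the conjugate of $g_0$ by $(v,u)\mapsto(-\varepsilon v,u)$. Then $g$ maps $(\theta'u,u)$ to $(\theta Wu,Wu)$. This means that $c\theta'+d=W$ and $a\theta'+b=\theta W$, which proves (a).

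(iv) If $N=1$ and $p=1$, then $\ch(p)=1$ and so $\beta=0$. In this case
\[
g_0=\begin{pmatrix}(W^\top)^{-1}&\varepsilon\big((W^\top)^{-1}\theta'-\theta W\big)\\0&W\end{pmatrix}.
\]
Since this matrix has integer entries, (b) follows.
\end{proof}

\begin{construction}\label{linear}
(Linear isomorphisms). Let $W\in\GL_n(\Z)$ and $\theta'\equiv W^\top\theta W$. Then the unitaries $U^{W\be_l}\in\T^n_\theta$ satisfy the relations prescribed by $\theta'$. We obtain a $*$-isomorphism $\varphi_W:\T^n_{\theta'}\to\T^n_\theta$ which maps each $U^k$ to a scalar multiple of $U^{Wk}$. Its winding matrix is $W$, and $\alpha_t\circ\varphi_W=\varphi_W\circ\alpha_{W^\top t}$ for all $t\in\T^n$.
\end{construction}

\begin{proof}[Proof of Theorem A]
Every full idempotent is similar to a full projection, so both ``only if'' statements follow from Theorem \ref{main}. The ``if'' statement in (a) is Construction \ref{linear}, and the one in (b) is the main theorem of \cite{Li04}.
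\end{proof}

\begin{corollary}\label{functorial}
If $\varphi$ and $\psi$ are composable isomorphisms between smooth noncommutative tori, then $W(\varphi\circ\psi)=W(\varphi)W(\psi)$.
\end{corollary}

\begin{proof}
We apply Theorem \ref{transport} to $\varphi_+$, $\psi_+$ and $(\varphi\circ\psi)_+$. The range of the Chern character spans $\Lambda^{\mathrm{ev}}\C^{n+1}$. Hence $\Lambda(W(\varphi\circ\psi)\oplus1)$ and $\Lambda(W(\varphi)W(\psi)\oplus1)$ agree on the forms $dx_l\wedge dx_{n+1}$.
\end{proof}

\section{The Diffeomorphism Group of a Noncommutative Torus}\label{sec:diff}

The goal of this section is Theorem B. Its main ingredient is that a flat unitary connection over $A^\sharp$ can be made constant by a gauge transformation. Throughout, $A=\T^n_\theta$. For $s\in\mathbb N_0$ let $H^s$ be the completion of $A$ in the norm
\[
\|a\|_{H^s}^2:=\sum_k(1+|k|)^{2s}|a_k|^2.
\]
These norms also define the topology of $A$. They satisfy $\|ab\|_{H^s}\le\|a\|_s\|b\|_{H^s}$ and $\|a\|_{H^s}^2\le\|a\|_{H^0}\|a\|_{H^{2s}}$. We start with approximate joint eigenvectors.

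\begin{lemma}\label{eigenvector}
There is a constant $K$, depending only on $n$, with the following property. Let $\eta_1,\ldots,\eta_n\in A$ be skew-adjoint, let $\epsilon>0$, and assume that
\[
\|\delta_j\eta_l-\delta_l\eta_j+[\eta_j,\eta_l]\|_0\le\epsilon\qquad\text{for all }j,l.
\]
Put $X_ja:=-\ii(\delta_ja+\eta_ja)$. Then there are $\mu\in[0,2\pi)^n$ and $\xi\in A$ with $\|\xi\|_{H^0}=1$ and
\[
\sum_j\|(X_j-\mu_j)\xi\|_{H^0}^2\le K\epsilon.
\]
\end{lemma}

\begin{proof}
In this proof $\|\cdot\|$ is the norm of $H^0$.

(i) Let $u_j:\R\to A$ solve $\dot u_j(t)=u_j(t)\alpha_{t\be_j}(\eta_j)$ with $u_j(0)=1$. The solution is given by the Dyson series, which converges because the norms $\|\cdot\|_s$ are submultiplicative. It is unitary because $\eta_j$ is skew-adjoint. The operators $E_j(t)a:=u_j(t)\alpha_{t\be_j}(a)$ form a smooth one-parameter group on $A$ with generator $\ii X_j$, and they preserve $\|\cdot\|$. By assumption $\|[X_j,X_l]a\|\le\epsilon\|a\|$. Differentiating $E_l(-t)X_jE_l(t)a$ therefore shows that
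\[
\|X_jE_l(t)a-E_l(t)X_ja\|\le\epsilon|t|\,\|a\|.
\]
Consequently, the function $y(t):=E_1(t_1)\cdots E_n(t_n)1$ on $\R^n$ satisfies $\|y(t)\|=1$ and
\[
\|(-\ii\partial_j-X_j)y(t)\|\le\epsilon|t|.
\]

(ii) Fix a nonzero function $\rho\in C_c^\infty(\R^n)$ and put $Y(t):=\rho(\sqrt\epsilon\,t)y(t)$. Part (i) gives
\[
\|(-\ii\partial_j-X_j)Y(t)\|\le\sqrt\epsilon\,\big(|\partial_j\rho(x)|+|x|\,|\rho(x)|\big),\qquad x:=\sqrt\epsilon\,t.
\]
Hence $\sum_j\int\|(-\ii\partial_j-X_j)Y\|^2dt\le K\epsilon\int\|Y\|^2dt$, where $K$ depends only on $\rho$. By Plancherel's theorem, the Fourier transform $\widehat Y:\R^n\to A$ satisfies
\[
\sum_j\int\|(\mu_j-X_j)\widehat Y(\mu)\|^2d\mu\le K\epsilon\int\|\widehat Y(\mu)\|^2d\mu.
\]
So for some $\mu\in\R^n$ the vector $\widehat Y(\mu)$ is nonzero and, after normalization, satisfies the required inequality. Finally, $X_j(\xi U^m)=(X_j\xi+2\pi m_j\xi)U^m$. Multiplying $\xi$ from the right by a suitable $U^m$ therefore moves $\mu$ into $[0,2\pi)^n$.
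\end{proof}

\begin{proposition}\label{flat}
\emph{(}Flat connections\emph{)}. Fix any scale, and let $\eta\in\Omega^1(A^\sharp)$ satisfy $\eta^*=-\eta$ and $d\eta+\eta^2=0$. Then there are an element $w\in A^\sharp$, represented by a sequence of unitaries of $A$, and a $1$-form $\mu$ with coefficients in $\R^\sharp$ such that
\[
dw=(\ii\mu-\eta)w.
\]
\end{proposition}

\begin{proof}
(i) Choose skew-adjoint representatives for the coefficients of $\eta$. For each $\nu$, Lemma \ref{eigenvector} applies with some $\epsilon_\nu>0$, where $(\epsilon_\nu)$ is negligible, and it yields $\mu_\nu\in[0,2\pi)^n$. We suppress the index $\nu$ for the moment. The embedding $H^1\subseteq H^0$ is compact. Hence the quadratic form $\sum_j\|(X_j-\mu_j)\xi\|^2_{H^0}$ attains its minimum $\lambda\le K\epsilon$ on the set $\{\xi\in H^1:\|\xi\|_{H^0}=1\}$. Let $\xi$ be a minimizer. Then $\|\xi\|_{H^1}$ is at most a constant times $1+\sqrt\lambda+\sum_j\|\eta_j\|_0$.

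The Euler--Lagrange equation $\sum_j(X_j-\mu_j)^2\xi=\lambda\xi$ has the form
\[
-\sum_j\delta_j^2\xi=b_0\xi+\sum_jb_j\delta_j\xi,
\]
where $b_0,\ldots,b_n\in A$ are polynomials in $\lambda$, the $\mu_j$, the $\eta_j$ and the $\delta_j\eta_j$. It gives
\[
\|\xi\|_{H^{s+2}}\le c_s\Big(1+\sum_{j=0}^n\|b_j\|_s\Big)\|\xi\|_{H^{s+1}}
\]
with constants $c_s$ which depend only on $s$ and $n$. By induction on $s$, the minimizers $\xi_\nu$ lie in $A$ and form a moderate sequence.

(ii) The sequences $(X_{j,\nu}-\mu_{j,\nu})\xi_\nu$ are moderate in each $H^s$ and negligible in $H^0$. By the interpolation inequality they are negligible in $A$. So the element $\xi\in A^\sharp$ represented by $(\xi_\nu)$ satisfies $d\xi=(\ii\mu-\eta)\xi$. It follows that $d(\xi^*\xi)=0$, and Lemma \ref{poincare} (a) gives $\xi^*\xi=\tau(\xi^*\xi)=1$.

Thus $(\xi_\nu^*\xi_\nu-1)$ is negligible. For large $\nu$ we may define $w_\nu:=\xi_\nu(\xi_\nu^*\xi_\nu)^{-1/2}\in A$, and the binomial series shows that $(w_\nu-\xi_\nu)$ is negligible. Each $w_\nu$ is an isometry, and hence a unitary because $\tau$ is a faithful trace. For the remaining $\nu$ we put $w_\nu:=1$.
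\end{proof}

\begin{theorem}\label{approxinner}
Let $\theta$ be nondegenerate and $\varphi\in\Diff(\T^n_\theta)$. Then $\varphi\in\overline{\Inn}(\T^n_\theta)$ if and only if $W(\varphi)=1$.
\end{theorem}

\begin{proof}
The Leibniz rule and the trace property show that inner automorphisms have winding matrix $1$. The winding matrix depends continuously on the unitaries $\varphi(U_l)$, so the condition is necessary. Conversely, let $W(\varphi)=1$. We proceed in four steps:

(i) We use Construction \ref{constr} with $B=C=A$. By Theorem \ref{derivations} (a) and (b), we may assume that $\eta^*=-\eta$, and that the coefficients of $\omega_l$ are represented by sequences of self-adjoint elements which converge to scalars. Put $\phi_l:=G\omega_l$. This element is central, and it is represented by self-adjoint elements $\phi_{l,\nu}$ which tend to $0$ in $A$. Lemmas \ref{poincare} and \ref{closed} give
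\[
\omega_l=dx_l+d\phi_l.
\]
They also give $d\eta+\eta^2=2\pi\ii\,\zeta=2\pi\ii\,dG\zeta$, because $\beta=0$. The form $2\pi\ii\,G\zeta$ is central and skew-adjoint. Subtracting it from $\eta$ does not change $\nabla$, so we may assume that $d\eta+\eta^2=0$. Let $w$ and $\mu$ be as in Proposition \ref{flat}. From $dV_l+[\eta,V_l]=2\pi\ii\,\omega_lV_l$ we obtain
\[
d(w^*V_lw)=2\pi\ii\,(dx_l+d\phi_l)\,w^*V_lw.
\]

(ii) The unitaries $v_{l,\nu}:=\exp(2\pi\ii\phi_{l,\nu})$ tend to $1$ in $A$ and define an element $v_l\in A^\sharp$. For $x\in A$, the exponential series gives
\begin{align*}
\|\sigma_m(\exp x)-\exp x\|_s&\le\exp(\|x\|_s)\,\|\sigma_mx-x\|_s,\\
\|\delta_j(\exp x)-(\delta_jx)\exp x\|_s&\le\exp(\|x\|_s)\,\|[x,\delta_jx]\|_s.
\end{align*}
Hence $v_l$ is central and $dv_l=2\pi\ii\,(d\phi_l)v_l$. By part (i), the unitary $v_l^*w^*V_lwU_l^*$ has differential zero. It is therefore a scalar $\lambda_l\in\C^\sharp$, and $|\lambda_{l,\nu}|\to1$. Since $v_l$ is central, $\lambda_lwU_lw^*=v_l^*V_l$ holds in $A^\sharp$. In particular,
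\[
\lambda_{l,\nu}\,w_\nu U_lw_\nu^*\longrightarrow V_l\quad\text{in }A.
\]

(iii) As $\theta$ is nondegenerate, Kronecker's theorem provides $m_\nu\in\Z^n$ such that $\ee(m_\nu^\top\theta\be_l)/\lambda_{l,\nu}\to1$ for all $l$. The inner automorphisms $\psi_\nu:=\Ad(w_\nu U^{m_\nu})$ then satisfy $\psi_\nu(U_l)\to\varphi(U_l)$ in $A$.

(iv) It remains to pass from the generators to all of $A$. The element $\psi_\nu(U^k)$ is a product of $|k|$ unitaries taken from a bounded subset of $A$ which does not depend on $\nu$. By the Leibniz rule, its derivatives of order $s$ have C*-norm $O((1+|k|)^s)$, uniformly in $\nu$. So the sequence $(\psi_\nu)$ is equicontinuous. It converges to $\varphi$ on the dense subalgebra spanned by the $U^k$, and hence on $A$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Theorem \ref{main} (b) and Corollary \ref{functorial}, the winding matrix defines a homomorphism from $\Diff(\T^n_\theta)$ to $\{W\in\GL_n(\Z):\,W^\top\theta W\equiv\theta\}$. It is surjective by Construction \ref{linear}, and its kernel is given by Theorem \ref{approxinner}.
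\end{proof}

\section{Principal Bundles with a Noncommutative Torus as Fibre}\label{sec:bundles}

In this section we prove Theorem C. The weight line bundles are recovered from their holonomy, and the required integrality comes from Theorem \ref{main} for the matrix $\theta\oplus0$. Thus the degenerate case of that theorem is needed even when the fibres are nondegenerate.

\begin{proposition}\label{bundles}
Let $M$ be a connected manifold, let $P$ and $P'$ be principal bundles over $M$ with structure groups $\T^n$ and $\T^{n'}$, and let $\theta$ and $\theta'$ be arbitrary. If there is a $C^\infty(M)$-linear isomorphism of algebras
\[
\Phi:\Gamma\A(P',\theta')\to\Gamma\A(P,\theta),
\]
then $n=n'$, and there is $W\in\GL_n(\Z)$ with $\theta'\equiv W^\top\theta W$ and $L_k(P')\cong L_{Wk}(P)$ for all $k\in\Z^n$.
\end{proposition}

\begin{proof}
The proof is divided into four steps:

(i) By Hadamard's lemma, the sections which vanish at a point $x\in M$ form the ideal generated by the scalar functions vanishing at $x$ (cf.\ \cite[Section 5]{Wag13}). Hence $\Phi$ induces an isomorphism $\varphi_x$ between the fibres over $x$, and Theorem A gives $n=n'$.

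Trivialize $P$ and $P'$ over an open set $O\subseteq M$. For each $b\in\T^n_{\theta'}$ the function $x\mapsto\varphi_x(b)$ is smooth, as we see by applying $\Phi$ to sections which are locally equal to $b$. Each $\varphi_x$ is continuous by Proposition \ref{continuity}. So the resulting linear map $\T^n_{\theta'}\to C^\infty(O,\T^n_\theta)$ has closed graph and is continuous. It follows that $(x,b)\mapsto\varphi_x(b)$ is smooth. The same holds for the inverse maps.

(ii) The matrix $W(\varphi_x)$ does not depend on the trivializations, because each $\alpha_t$ has winding matrix $1$. It depends continuously on $x$, and it lies in $\GL_n(\Z)$ by Theorem \ref{main} (b). So it is a constant matrix $W$, and $\theta'\equiv W^\top\theta W$.

(iii) Choose a principal connection on $P$. In a local trivialization, the induced covariant derivative on $\A(P,\theta)$ has the form $\mathcal D=d_M+\sum_ja_j\delta_j$, where $d_M$ is the de Rham differential of $M$ and the $a_j$ are $1$-forms. On $L_k(P)$ it restricts to the connection with connection form $2\pi\ii\sum_jk_ja_j$.

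Fix $l$. A nowhere vanishing local section $s$ of $L_{\be_l}(P')$ is an invertible local section of $\A(P',\theta')$. Using the fibrewise trace, we define the $1$-form
\[
\vartheta_s:=\tau\big(\Phi(s)^{-1}\mathcal D\Phi(s)\big).
\]
For a nowhere vanishing function $g$ we have $\vartheta_{gs}=\vartheta_s+g^{-1}d_Mg$. So the $\vartheta_s$ are the connection forms of a connection on $L_{\be_l}(P')$.

(iv) Let $\gamma:\T\to M$ be a smooth loop. Since $\T^n$ is connected, we can trivialize $\gamma^*P$ and $\gamma^*P'$. By part (i), the maps $\varphi_{\gamma(t)}$ then assemble to an isomorphism
\[
\varphi_\gamma:\T^{n+1}_{\theta'\oplus0}=C^\infty(\T,\T^n_{\theta'})\longrightarrow C^\infty(\T,\T^n_\theta)=\T^{n+1}_{\theta\oplus0}.
\]
Along $\gamma$ we use the frame $s=U_l$, and we put $V_l(t):=\varphi_{\gamma(t)}(U_l)$. Then
\begin{align*}
\oint_\gamma\vartheta_s
&=\int_0^1\tau\big(V_l(t)^{-1}\dot V_l(t)\big)\,dt+2\pi\ii\sum_jW_{jl}\oint_\gamma a_j\\
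&=2\pi\ii\,W(\varphi_\gamma)_{n+1,l}+2\pi\ii\sum_jW_{jl}\oint_\gamma a_j.
\end{align*}
By Theorem \ref{main} (b), $W(\varphi_\gamma)_{n+1,l}$ is an integer. Hence the connections on $L_{\be_l}(P')$ and $L_{W\be_l}(P)$ have the same holonomy along every loop. So $\Hom(L_{\be_l}(P'),L_{W\be_l}(P))$ has a nowhere vanishing parallel section, and the two line bundles are isomorphic. The claim for general $k$ follows by taking tensor products.
\end{proof}

\begin{proof}[Proof of Theorem C]
(a) $\Rightarrow$ (b): For nondegenerate $\theta$ the centre of $\T^n_\theta$ is $\C$, so the centre of $\Gamma\A(P,\theta)$ is $C^\infty(M)$. An isomorphism as in (a) thus restricts to an isomorphism $C^\infty(M')\to C^\infty(M)$. All characters of these algebras are point evaluations (cf.\ \cite[Section 3]{Wag13}). Hence this restriction is the pull-back along a bijection $f:M\to M'$. Both $f$ and $f^{-1}$ pull smooth functions back to smooth functions, so $f$ is a diffeomorphism. We now apply Proposition \ref{bundles} to $P$ and $f^*P'$.

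(b) $\Rightarrow$ (c): A principal $\T^n$-bundle is the fibre product of the unit circle bundles of its line bundles $L_{\be_1},\ldots,L_{\be_n}$, and the isomorphisms in (b) can be chosen unitary. They therefore give a diffeomorphism $\widetilde f:P\to P'$ over $f$ which is equivariant along the automorphism $t\mapsto W^\top t$ of $\T^n$. By Construction \ref{linear}, the map $[\widetilde f(y),b]\mapsto[y,\varphi_W(b)]$ is a well-defined isomorphism of $*$-algebra bundles over $f^{-1}$. It induces the desired isomorphism of the section algebras.

The implication (c) $\Rightarrow$ (a) is trivial.
\end{proof}

\begin{remark}
(The role of nondegeneracy). Theorem C fails for $\theta=0$. In this case $\Gamma\A(P,\theta)=C^\infty(P)$, and the circle bundles mentioned at the beginning of the Introduction are counterexamples. Proposition \ref{bundles} shows what survives for degenerate matrices.
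\end{remark}

\section{Outlook: Varying Fibres and Finite Smoothness}

Theorem C concerns bundles whose fibres are all the same noncommutative torus. We have not treated arbitrary fixed point algebras, as in \cite[Section 9]{Wag13}. The next case to consider is that of the bundles of \cite{ENOO09}, in which the matrix $\theta$ varies over the base.

\begin{openproblem}
(Varying fibres). Classify the smooth total spaces of noncommutative principal torus bundles whose fibres $\T^n_{\theta(x)}$ depend on the base point $x$. Theorem A applies to each fibre, but an adapted scale for one fibre need not be adapted to the others.
\end{openproblem}

The proof of Theorem \ref{derivations} uses the rapid decay of Fourier coefficients, and Theorem A is false for the C*-algebras. This suggests a second question.

\begin{openproblem}
(Finite smoothness). For which $r$ does the algebra of $C^r$-vectors in $A_\theta$ determine $\theta$ up to congruence? Can $r$ be chosen to depend only on $n$?
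\end{openproblem}

\appendix

\section{Automatic Continuity of Isomorphisms}\label{app:cont}

This appendix justifies working with purely algebraic isomorphisms. Compare \cite{EL07} for results of this kind.

\begin{proposition}\label{continuity}
Let $p\in\M_N(\T^n_\theta)$ be a nonzero projection. Then every isomorphism of algebras $\varphi:\T^{n'}_{\theta'}\to p\M_N(\T^n_\theta)p$ is a homeomorphism.
\end{proposition}

\begin{proof}
(i) Let $x$ be an element of the C*-algebra $p\M_N(A_\theta)p$, with spectral radius $r(x)$. We claim that $|\tau(x)|\le\tau(p)r(x)$. By scaling, it suffices to show that $r(x)<1$ implies $|\tau(x)|\le\tau(p)$. As in \cite{MW79}, put
\[
y:=\Big(p+\sum_{j\ge1}(x^*)^jx^j\Big)^{1/2}.
\]
This element is invertible in $p\M_N(A_\theta)p$, and $x^*y^2x=y^2-p$. Hence $yxy^{-1}$ is a contraction, and $|\tau(x)|=|\tau(yxy^{-1})|\le\tau(p)$.

(ii) Let $b\in\T^{n'}_{\theta'}$. The spectrum of $\varphi(b)$ in $p\M_N(A_\theta)p$ is contained in the spectrum of $b$ in $\T^{n'}_{\theta'}$, which equals its spectrum in $A_{\theta'}$. So part (i) gives $|\tau(\varphi(b))|\le\tau(p)\|b\|_0$.

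Now suppose that $b_j\to0$ and $\varphi(b_j)\to x$. Since $\varphi$ is surjective, $x^*=\varphi(b)$ for some $b$. Then
\[
\tau(xx^*)=\lim_j\tau(\varphi(b_jb))=0,
\]
and so $x=0$. The closed graph theorem and the open mapping theorem complete the proof.
\end{proof}

\begin{thebibliography}{BCEN87}

\bibitem[BEJ84]{BEJ84}
O.~Bratteli, G.~A.~Elliott and P.~E.~T.~Jorgensen, \emph{Decomposition of unbounded derivations into invariant and approximately inner parts}, J. Reine Angew. Math. \textbf{346} (1984), 166--193.

\bibitem[BCEN87]{BCEN87}
B.~Brenken, J.~Cuntz, G.~A.~Elliott and R.~Nest, \emph{On the classification of noncommutative tori, III}, Contemp. Math. \textbf{62} (1987), 503--526.

\bibitem[Col84]{Col84}
J.-F.~Colombeau, \emph{New Generalized Functions and Multiplication of Distributions}, North-Holland, Amsterdam, 1984.

\bibitem[Con80]{Con80}
A.~Connes, \emph{C*-alg\`ebres et g\'eom\'etrie diff\'erentielle}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{290} (1980), A599--A604.

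\bibitem[CR87]{CR87}
A.~Connes and M.~A.~Rieffel, \emph{Yang--Mills for non-commutative two-tori}, Contemp. Math. \textbf{62} (1987), 237--266.

\bibitem[CEGJ85]{CEGJ85}
J.~Cuntz, G.~A.~Elliott, F.~M.~Goodman and P.~E.~T.~Jorgensen, \emph{On the classification of noncommutative tori, II}, C. R. Math. Rep. Acad. Sci. Canada \textbf{7} (1985), 189--194.

\bibitem[DEKR85]{DEKR85}
S.~Disney, G.~A.~Elliott, A.~Kumjian and I.~Raeburn, \emph{On the classification of noncommutative tori}, C. R. Math. Rep. Acad. Sci. Canada \textbf{7} (1985), 137--141.

\bibitem[ENO09]{ENOO09}
S.~Echterhoff, R.~Nest and H.~Oyono-Oyono, \emph{Principal non-commutative torus bundles}, Proc. London Math. Soc. (3) \textbf{99} (2009), 1--31.

\bibitem[Ell84]{Ell84}
G.~A.~Elliott, \emph{On the K-theory of the C*-algebra generated by a projective representation of a torsion-free discrete abelian group}, in: Operator Algebras and Group Representations, Vol.~I (Neptun, 1980), Pitman, Boston, 1984, 157--184.

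\bibitem[Ell86]{Ell86}
G.~A.~Elliott, \emph{The diffeomorphism group of the irrational rotation C*-algebra}, C. R. Math. Rep. Acad. Sci. Canada \textbf{8} (1986), 329--334.

\bibitem[EL07]{EL07}
G.~A.~Elliott and H.~Li, \emph{Morita equivalence of smooth noncommutative tori}, Acta Math. \textbf{199} (2007), 1--27.

\bibitem[EL08]{EL08}
G.~A.~Elliott and H.~Li, \emph{Strong Morita equivalence of higher-dimensional noncommutative tori. II}, Math. Ann. \textbf{341} (2008), 825--844.

\bibitem[Kod90]{Kod90}
K.~Kodaka, \emph{A diffeomorphism of an irrational rotation C*-algebra by a non-generic rotation}, J. Operator Theory \textbf{23} (1990), 73--79.

\bibitem[Li04]{Li04}
H.~Li, \emph{Strong Morita equivalence of higher-dimensional noncommutative tori}, J. Reine Angew. Math. \textbf{576} (2004), 167--180.

\bibitem[MW79]{MW79}
G.~J.~Murphy and T.~T.~West, \emph{Spectral radius formulae}, Proc. Edinburgh Math. Soc. (2) \textbf{22} (1979), 271--275.

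\bibitem[Rie81]{Rie81}
M.~A.~Rieffel, \emph{C*-algebras associated with irrational rotations}, Pacific J. Math. \textbf{93} (1981), 415--429.

\bibitem[Rie88]{Rie88}
M.~A.~Rieffel, \emph{Projective modules over higher-dimensional non-commutative tori}, Canad. J. Math. \textbf{40} (1988), 257--338.

\bibitem[RS99]{RS99}
M.~A.~Rieffel and A.~Schwarz, \emph{Morita equivalence of multidimensional noncommutative tori}, Internat. J. Math. \textbf{10} (1999), 289--299.

\bibitem[Sch98]{Sch98}
A.~Schwarz, \emph{Morita equivalence and duality}, Nuclear Phys. B \textbf{534} (1998), 720--738.

\bibitem[SW17]{SW17}
K.~Schwieger and S.~Wagner, \emph{Part I, Free actions of compact Abelian groups on C*-algebras}, Adv. Math. \textbf{317} (2017), 224--266.

\bibitem[Wag13]{Wag13}
S.~Wagner, \emph{A geometric approach to noncommutative principal torus bundles}, Proc. London Math. Soc. (3) \textbf{106} (2013), 1179--1222; arXiv:1108.4294.

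\bibitem[WZ90]{WZ90}
M.~Y.~Wang and W.~Ziller, \emph{Einstein metrics on principal torus bundles}, J. Differential Geom. \textbf{31} (1990), 215--248.

\end{thebibliography}

\end{document}
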